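\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\U}{\mathfrak{U}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\HOM}{\operatorname{HOM}}
\newcommand{\END}{\operatorname{END}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Braid relations for even and odd Chuang--Rouquier complexes}
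\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Chuang--Rouquier complexes of a Kac--Moody 2-supercategory over a field satisfy the braid relations on the homotopy category of every integrable 2-representation. The Cartan matrix and the parities of the simple roots are arbitrary. In the purely even case this is a conjecture of Rouquier, previously known in simply-laced type. For 2-representations with weights in the Tits cone the relations are coherent and define an action of the Artin group. This applies to the derived equivalences between spin blocks of symmetric groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $\g$ be a Kac--Moody algebra with Weyl group $W$, and let $m_{ij}$ be the order of the product $s_is_j$ of two simple reflections. On an integrable $\g$-module, each $s_i$ lifts to an operator with two basic properties: it is invertible, and together with the other lifts it satisfies the braid relations. On an integrable 2-representation $\V$, the operator is replaced by a complex of functors $\Theta_i$. The first property is known to survive, for both even and odd simple roots. In this article we prove that the second one does too.

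\subsection{Chuang--Rouquier equivalences}

For an even simple root, $\Theta_i$ was shown to be a derived equivalence by Chuang and Rouquier \cite{CR}, and an equivalence of homotopy categories by Rouquier \cite{Rou}. Ebert, Lauda and Vera \cite[Theorem 5.19]{ELV} defined $\Theta_i$ for an odd simple root and proved that it is invertible on $K^b(\V)$. The same result was obtained independently by Brundan and Kleshchev \cite{BK}. These are statements about one simple root at a time. In particular, the equivalence $\Theta_w$ of \cite[Corollary 6.2]{ELV}, used there for Brou\'e's conjecture, is attached to a reduced word rather than to an element of $W$.

In the even setting, Rouquier conjectured in \cite{Rou} that the $\Theta_i$ satisfy the braid relations. Cautis and Kamnitzer \cite{CK} proved this in simply-laced type. Later work has clarified how $\Theta_i$ interacts with the Chevalley generators, in simply-laced type \cite{ALLR,HLLY,McN} and in a geometric model for symmetric type \cite{Lan}. Reflection functors for quiver Hecke algebras now exist in all symmetrizable types \cite{KKOP,Mur}, and Murata proved that they satisfy braid relations. Those functors categorify Lusztig's symmetries on subalgebras of $U_q^-(\g)$, and are not defined on general 2-representations. As far as we know, the relations for the $\Theta_i$ with $m_{ij}=4$ or $6$ have remained open, with or without odd roots.

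\subsection{Braid relations in all types}

Let $\V$ be an integrable 2-representation of the Kac--Moody 2-supercategory of Brundan and Ellis \cite{BE}. Write $|i|$ for the parity of $i$, write $\lambda_i=\la h_i,\lambda\ra$, and let $\Pi$ be the parity shift. Our main result, Theorem~\ref{thm:main}, states that whenever $m_{ij}<\infty$ there is an even isomorphism
\begin{equation}\label{eq:braid}
\underbrace{\Theta_i\Theta_j\Theta_i\cdots}_{m_{ij}}1_\lambda\;\cong\;\Pi^{|i||j|\lambda_i\lambda_j}\,\underbrace{\Theta_j\Theta_i\Theta_j\cdots}_{m_{ij}}1_\lambda
\end{equation}
of functors on $K^b(\V_\lambda)$. The Cartan matrix need not be symmetrizable, and $\V$ need not be graded, abelian or Hom-finite. The parity shift occurs only for two commuting odd roots. This is also where the spin braid relations of Clark and Hill \cite{CH} differ from the ordinary ones.

\subsection{Applications}

In Theorem~\ref{thm:coherent} we show that the isomorphisms \eqref{eq:braid} can be made coherent if $\g$ is symmetrizable and the weights of $\V$ lie in the Tits cone or its negative. The Artin group then acts on $K^b(\V)$. This covers all integrable 2-representations in finite type and all cyclotomic quiver Hecke superalgebras, including those governing spin blocks of symmetric groups. For the remaining weights we have \eqref{eq:braid}, but we do not know whether a coherent choice exists.

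We also extend to all finite types the theorem of Halacheva, Licata, Losev and Yacobi \cite{HLLY} that $\Theta_{w_0}$ is exact up to shift on isotypic 2-representations. In purely even finite type, we lift Lusztig's symmetries to the homotopy category of the 2-category itself.

\subsection{Specifics}

We never write down a map between the two sides of \eqref{eq:braid}. We show instead that one side composed with the inverse of the other is concentrated in homological degree zero, and then identify it by its class in a Grothendieck group. The criterion for concentration is in Section~\ref{sec:setup}. To apply it we need $\Theta_wE_j$ to agree with $E_k\Theta_w$ whenever $w\alpha_j=\alpha_k$.

Sections~\ref{sec:shifted} and~\ref{sec:serre} describe conjugation by a single $\Theta_i$. Section~\ref{sec:faithful} proves the part of the nondegeneracy conjecture of \cite{BE} that we need. In Section~\ref{sec:braid} we show that conjugation by $\Theta_i$ preserves a semistability condition, which lets us follow $E_j$ through a rank two root system uniformly in all types. The applications are in Section~\ref{sec:app}.

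\section{Kac--Moody 2-supercategories}\label{sec:setup}

\subsection{Conventions}

Let $(-d_{ij})_{i,j\in I}$ be a generalized Cartan matrix. Each $i\in I$ has a parity $|i|$, and $d_{ij}$ is even when $i$ is odd. Let $\Bbbk$ be a field, of characteristic different from $2$ if some $i$ is odd. Let $\U$ be the 2-supercategory of \cite{BE}, for any choice of its parameters.

Its objects are the integral weights, and its 1-morphisms are generated by $E_i1_\lambda\colon\lambda\to\lambda+\alpha_i$ and $F_i1_\lambda\colon\lambda\to\lambda-\alpha_i$. The $E_i$ carry dots $x$ of parity $|i|$ and crossings $\tau\colon E_iE_j\to E_jE_i$ of parity $|i||j|$, which satisfy the quiver Hecke superalgebra relations. There are even 2-morphisms $\eta,\varepsilon$ making $F_i$ right adjoint to $E_i$. The mate $\sigma\colon E_jF_i\to F_iE_j$ of $\tau$ is invertible for $i\ne j$. For $i=j$ it becomes invertible after adding $|\lambda_i|$ copies of $1_\lambda$ to one side.

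A 2-representation $\V=\bigoplus\V_\lambda$ is an action of $\U$ on additive, idempotent complete supercategories with a parity shift. It is \emph{integrable} if all $E_i$ and $F_i$ are locally nilpotent. Homotopy categories are formed with even morphisms, of degree zero if there is a grading.

\emph{Until Theorem~\ref{thm:main}, $\g$ has finite type.} Then $\U$ is graded: an $i$-dot has degree $2d_i$, where the $d_i$ symmetrize the Cartan matrix. A \emph{shift} means a shift of degree and parity, never a homological shift. We write $\cong$ for an even isomorphism of degree zero and $\approx$ for an isomorphism up to shift. We write $\HOM$ and $\END$ for morphisms of all degrees and parities. For complexes, $X\perp Y$ means that $\HOM(X,Y[r])=0$ for all $r$. The \emph{weight} of a 1-morphism $\lambda\to\mu$ is $\mu-\lambda$.

A \emph{word} is a product of $E_i$'s. Let $\cH$ be the monoidal supercategory of words, generated by dots and crossings subject to the quiver Hecke relations. We use the following known results.

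\begin{enumerate}
\item[(R1)] \cite{KKT} Morphism spaces of $\cH$ have bases $\tau_wx^\alpha$ and $x^\alpha\tau_w$. Here $w$ runs over colour-preserving permutations, each with any fixed reduced expression. Changing the reduced expression, or moving a dot through crossings, introduces only signs and terms with fewer crossings. Three strands satisfy the braid relation up to sign, unless they are coloured $i,j,i$ with $i\neq j$.

\item[(R2)] \cite[\S\S5--8]{BE} Every 1-morphism $X$ has a left adjoint and a right adjoint $X^\vee$. The spaces $\HOM$ are finite-dimensional in each degree. Between words, they are spanned by morphisms of $\cH$ times monomials in the clockwise bubbles $b_{i,r}$, $r\ge1$, placed on the right. The bubble $b_{i,r}$ has degree $2d_ir$. Sliding a bubble through a strand gives a nonzero multiple of the same bubble, plus terms with dots on that strand. For odd $i$, the \emph{odd bubble} $b_{i,1}$ slides with no extra terms, squares to zero, and divides every $b_{i,r}$ with $r$ odd. The remaining bubbles are even.

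\item[(R3)] \cite{KK,KKO,KKO2}, \cite[\S16]{BK} Let $\kk$ be a polynomial ring over $\Bbbk$ on finitely many even generators of positive degree, and let $\kappa$ be dominant. Let $a_i\in\kk[u]$ be monic and homogeneous of degree $\kappa_i$ in $u$. For odd $i$, assume that all exponents of $u$ in $a_i$ have the same parity. Impose on $\cH\otimes\kk$ the relations $a_i(x)=0$ on the rightmost strand. The Karoubi envelope $\cL(a)$ of the quotient is an integrable 2-representation, in which $E_i$ acts by left multiplication. The empty word $\varnothing$ has weight $-\kappa$, and $\END(\varnothing)=\kk$. For $r\le\kappa_i$, the bubble $b_{i,r}$ acts on $\varnothing$ by the coefficient of $u^{\kappa_i-r}$ in $a_i$, times a nonzero scalar (see the proof of \cite[Proposition 4.7]{ELV}). For $\kk=\Bbbk$ we write $\cL(\kappa)$. It has finite-dimensional morphism spaces and categorifies the irreducible module of lowest weight $-\kappa$.
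\end{enumerate}

\subsection{Bounded quotients}

Form $\dot\U$ from $\U$ by adjoining shifts, finite direct sums and images of idempotents, and keeping only the even 2-morphisms of degree zero. This is an ordinary 2-category. Fix a coset of the root lattice and exhaust it by an increasing sequence of finite sets. Let $\U_N$ be the quotient of the corresponding part of $\dot\U$ in which $1_\mu=0$ for all $\mu$ outside the $N$th set. Its morphism categories are Krull--Schmidt by (R2).

Let $G_N$ be the $\mathbb Q$-vector space with basis the indecomposable 1-morphisms of $\U_N$ up to shift. Bounded complexes have classes in $G_N$. Left composition with $E_i,F_i$ gives locally nilpotent operators $e_i,f_i$ with $[e_i,f_j]=\delta_{ij}h_i$. The Serre relations follow. For instance, $\mathrm{ad}(e_i)^{1+d_{ij}}e_j$ commutes with $f_i$ and raises $h_i$-weights, so it vanishes on a locally finite $\mathfrak{sl}_2$-module. Thus $G_N$ is an integrable $\g$-module.

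Consider systems $X=(X_N)$ of bounded complexes of 1-morphisms of $\U_N$, with isomorphisms of complexes between $X_N$ and the image of $X_{N+1}$. Define the Hom complex of two systems as the inverse limit of the Hom complexes, and let $\D$ be the resulting homotopy 2-category. Its morphism categories are triangulated. The terms in the limit are finite-dimensional, so the Mittag-Leffler condition gives
\[
\Hom_\D(X,Y)=\varprojlim\Hom_{K^b(\U_N)}(X_N,Y_N).
\]
In particular, a morphism of $\D$ is invertible as soon as it is invertible for each $N$. An identity in $\D$ for a subdiagram of $I$ implies the same identity for $I$.

\begin{lemma}\label{lem:acts}
Let $\V$ be an integrable 2-representation. Objects of $\D$ define functors on $K^b(\V)$, and isomorphisms in $\D$ define natural isomorphisms.
\end{lemma}

\begin{proof}
It suffices to show that each $P\in\V_\lambda$ generates a 2-representation with finitely many weights, since $\U_N$ then acts on it for large $N$. Take the vector space with basis the indecomposables $X$ of $\dot\U1_\lambda$, up to shift, with $XP\neq0$. As above, it is an integrable $\g$-module. The submodule generated by $[1_\lambda]$ is finite-dimensional, and it contains the class of every product of $E_i$'s and $F_i$'s. So the products that do not kill $P$ have only finitely many weights.
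\end{proof}

\begin{lemma}\label{lem:recognize}
Let $Y$ be a 1-morphism such that $\END(Y)$ is spanned by the identity and elements of positive degree. Let $X\in\D$. If each $X_N$ is isomorphic to a 1-morphism with class $[Y]$ in $G_N$, then $X\approx Y$ in $\D$.
\end{lemma}

\begin{proof}
In $\U_N$, the 1-morphism $Y$ is zero or indecomposable, so $X_N\approx Y$. Once $Y$ is nonzero, the shift is unique, hence independent of $N$. After this shift the spaces $\Hom(X_N,Y)$ are lines spanned by isomorphisms, and the transition maps are bijective.
\end{proof}

By (R2), the lemma applies to $1_\lambda$, $F_i1_\lambda$ and the divided powers of $E_i$.

\subsection{A criterion for concentration}

The criterion below is an additive form of a principle of Chuang and Rouquier \cite{CRp}: a perverse equivalence with zero perversity is exact. We use the following elementary fact. A bounded complex $X$ over an idempotent complete additive category is isomorphic to an object in degree $0$ if and only if $\Hom(Y,X[r])=0=\Hom(X,Y[r])$ for all objects $Y$ and all $r>0$. Indeed, these conditions make the outermost differentials split.

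\begin{definition}
Let $\U_N^\nu$ be the quotient of $\U_N$ in which $1_{\nu-\alpha_k}=0$ for all $k\in I$. We say that $X\in\D$ has \emph{position $r$ at $\nu$} if, for every $N$ and every 1-morphism $Y$ with source $\nu$, the complex $XY$ is isomorphic in $K^b(\U_N^\nu)$ to a 1-morphism placed in degree $r$.
\end{definition}

By the $\mathfrak{sl}_2$ relations, the 1-morphisms of $\U_N^\nu$ with source $\nu$ are summands of sums of shifts of words. Those with target $\nu$ are their adjoints.

\begin{lemma}\label{lem:position}
\begin{enumerate}
\item[(a)] $X$ has position $r$ at $\nu$ if and only if $Y'XY$ is concentrated in degree $r$ in each $K^b(\U_N^\nu)$, for all $Y$ with source $\nu$ and $Y'$ with target $\nu$.
\item[(b)] Positions add under composition, and taking adjoints negates them.
\item[(c)] If $X$ has position $0$ at every $\nu$, then each $X_N$ is isomorphic to a 1-morphism.
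\end{enumerate}
\end{lemma}

\begin{proof}
By adjunction, morphisms between $XY[s]$ and a 1-morphism, in either direction, are morphisms between $1_\nu$ and some $Y'XY[s]$. So (a) follows from the fact above. The same argument shows that $Y'X$ is concentrated in degree $r$, and (b) follows.

For (c), list the weights $\nu_1,\nu_2,\dots$ of $\U_N$ in order of increasing height. Suppose that $X_N$ has its last term $X^n$ in degree $n>0$. We claim that every map $f\colon Y1_{\nu_t}Y'\to X^n$ factors through the differential. The quotient of $\U_N$ by $1_{\nu_1},\dots,1_{\nu_{t-1}}$ is a quotient of $\U_N^{\nu_t}$. In it, $\Hom(Y1_{\nu_t}Y',X[n])=0$ by adjunction and (a). So $f$ factors through the differential, up to a sum of maps that factor through 1-morphisms $Y_11_{\nu_s}Y_1'$ with $s<t$. The claim follows by induction on $t$.

Taking $f$ to be the identity of $X^n$, we see that the last differential splits, so $X^n$ can be removed. Terms in negative degree are removed dually.
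\end{proof}

\section{Shifted Chuang--Rouquier complexes}\label{sec:shifted}

In this section $I=\{i\}$, of either parity. We omit $i$ and identify $\lambda$ with $\lambda_i$.

\subsection{Definition}

Let $S^r$ be the common cokernel and $L^r$ the common kernel of the crossings $\tau_1,\dots,\tau_{r-1}$ on $E^r$. Both are direct summands of $E^r$, cut out by the standard primitive idempotents of the even or odd nilHecke algebra. Both are isomorphic up to shift to the image of $\tau_{w_0}$. There are projections $S^aS^b\to S^{a+b}$ and inclusions $L^{a+b}\to L^aL^b$. The right adjoint $(L^s)^\vee$ is the common cokernel of the crossings on $F^s$. The divided powers $E^{(r)}$ and $F^{(s)}$ are the usual balanced degree shifts of $S^r$ and $(L^s)^\vee$.

Call a sequence of 1-morphisms $Y_r$ with maps $EY_r\to Y_{r+1}$ a \emph{module} if the composites $L^2Y_r\to E^2Y_r\to Y_{r+2}$ vanish. An example is $S=(S^r)$. For a fixed value of $s-r$, let $K(Y)$ have the term $(L^s)^\vee Y_r$ in degree $r$, with differential
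\[
(L^s)^\vee Y_r\xrightarrow{\ \eta\ }(L^s)^\vee FEY_r\longrightarrow(L^{s+1})^\vee Y_{r+1}.
\]
By adjunction $\HOM(Z,K(Y)^r)=\HOM(L^sZ,Y_r)$. The differential sends $f$ to
\begin{equation}\label{eq:diff}
L^{s+1}Z\longrightarrow EL^sZ\xrightarrow{\ Ef\ }EY_r\longrightarrow Y_{r+1},
\end{equation}
so it squares to zero.

\begin{definition}
For $k\in\mathbb Z$, let $C_k1_\lambda\in\D$ be $K(S)1_\lambda$ with $s-r=\lambda-k$. Its target is $-\lambda+2k$. The \emph{Chuang--Rouquier complex} $\Theta1_\lambda$ is the degree shift of $C_01_\lambda$ whose $r$th term is $q^rF^{(\lambda+r)}E^{(r)}$. Here $q$ is the shift by $d_i$, in the direction that makes the differential have degree zero.
\end{definition}

This is the complex of \cite{Rou} in the even case and of \cite[Definition 5.1]{ELV} in the odd case. By \cite{Rou} and \cite[Theorem 5.19]{ELV}, it induces an equivalence on the homotopy category of every integrable 2-representation. Applying this to $\U_N1_\lambda$ shows that $\Theta$ is invertible in $\D$, with inverse $\Theta^\vee$.

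\subsection{Exactness}

Let $R_m$ be the quotient of the even or odd nilHecke algebra on $m$ strands by the ideal generated by $x_1^\ell$. Strands are numbered from the right, and $R_m=0$ for $m>\ell$. Fix $a,b\geq0$. For $m\ge\max(a,b)$ put
\[
K^m=R_m\Big/\Big(\sum_{a<t<m}\tau_tR_m+\sum_{b<t<m}R_m\tau_t\Big).
\]
The natural maps $R_m\to R_{m+1}$ make $K^\bullet$ a complex. The next lemma is the computation of \cite{V2} and \cite[Theorem 5.11]{ELV}. We include it because we need it for all $a,b$, and at the first term.

\begin{lemma}\label{lem:exact}
The complex $K^\bullet$ is exact at every $m<\ell$.
\end{lemma}

\begin{proof}
By \cite[Theorem 5.9]{ELV} in the odd case and \cite{V2} in the even case, $K^m$ has a basis consisting of the $x^\alpha\tau_w$ with
\[
0\le\alpha_t\le\ell-t,\qquad\alpha_{a+1}>\dots>\alpha_m,\qquad w(b+1)<\dots<w(m).
\]
Let $c=c(\alpha)$ be the largest integer in $[0,m-a]$ such that $\alpha$ ends in $(c-1,\dots,1,0)$. Form $\alpha^+$ by replacing this ending with $(c,\dots,1,0)$, and put $w^+=s_{m-c+1}\cdots s_mw$. We have
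\[
x_t^{k+1}x_{t+1}^k\tau_t\equiv\pm x_t^kx_{t+1}^k\pmod{\tau_tR_{m+1}}.
\]
Applying this for $t=m-c+1,\dots,m$ shows that the differential sends $x^\alpha\tau_w$ to $\pm x^{\alpha^+}\tau_{w^+}$.

Call $(\alpha,w)$ \emph{special} if $m>b$ and $w(m)>m-c$. In that case $w^+$ has a descent at $m$, so the image is zero. Otherwise, for $m<\ell$, the pair $(\alpha^+,w^+)$ indexes a basis element of $K^{m+1}$. It is special, since $w^+(m+1)=m+1-c$ and $c(\alpha^+)>c$. Conversely, every special pair $(\alpha',w')$ in degree $m+1$ arises from exactly one non-special pair, recovered by taking $c=m+1-w'(m+1)$. So the special pairs give a basis of both the cycles and the boundaries in each degree $m<\ell$.
\end{proof}

\subsection{Commutation relations}

For even $i$, relations such as (b) below appear in \cite{Ca,V2}. Shifted complexes of singular Soergel bimodules are studied in \cite{HRW}.

\begin{proposition}\label{prop:rankone}
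The following hold in $\D$.
\begin{enumerate}
\item[(a)] $C_k\cong0$ for $k<0$, and $C_k\approx E^{(k)}\Theta$ for $k\ge0$.
\item[(b)] $\Theta E\approx F\Theta[1]$ and $E\Theta\approx\Theta F[1]$.
\end{enumerate}
\end{proposition}

\begin{proof}
We claim that $C_k1_\lambda$ has position $(\ell-\lambda)/2$ at $\nu=-\ell$. If $\ell<0$, then $1_\nu=0$ in $\U_N^\nu$ and there is nothing to prove. Otherwise, by Lemma~\ref{lem:position}(a), it suffices to study $Z=1_\nu F^bC_kE^a1_\nu$, where $\lambda=\nu+2a$.

We may work in the universal quotient $\dot\U1_\nu/(F1_\nu)$. By \cite{Rou} and \cite[Proposition 4.7]{ELV}, the algebra $A=\END(1_\nu)$ there is connected graded, and $\END(E^m1_\nu)$ is free over $A$ with reduction $R_m$. The terms of $Z$ are sums of shifts of $1_\nu$. By \eqref{eq:diff}, $\HOM(1_\nu,Z)\otimes_A\Bbbk$ is the complex $K^\bullet$, up to signs, with $m=a+r$. By Lemma~\ref{lem:exact}, the minimal model of $Z$ is concentrated in degree $\ell-a$. This proves the claim.

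It follows that $C_k\Theta^{-1}$, $\Theta E\Theta^{-1}[-1]$ and $\Theta F\Theta^{-1}[1]$ have position $0$ at every $\nu$. So they are 1-morphisms in each $\U_N$. On $G_N$, the complex $\Theta$ acts by $\theta=\exp(-e)\exp(f)\exp(-e)$, and
\[
\sum_k[C_k]=\exp(f)\exp(-e)=\exp(e)\,\theta,\qquad\theta e\theta^{-1}=-f,\qquad\theta f\theta^{-1}=-e.
\]
Hence the three classes are $e^k/k!$ (zero if $k<0$), $f$ and $e$. Now apply Lemma~\ref{lem:recognize}.
\end{proof}

\section{Serre complexes}\label{sec:serre}

Let $I=\{i,j\}$ and $d=d_{ij}$. The symbols $E,F,S^a,L^b,C_k,\Theta$ refer to $i$.

\subsection{Orthogonality}

By (R1), the crossing $EE_j\to E_jE$ induces maps $L^bE_j\to E_jL^b$ and $S^aE_j\to E_jS^a$.

\begin{definition}
The \emph{Serre complex} $\Sigma_n$ has the term $L^bE_jS^a$ in degree $a$, where $a+b=n$. Its differential is
\[
L^bE_jS^a\to L^{b-1}EE_jS^a\xrightarrow{\ \tau\ }L^{b-1}E_jES^a\to L^{b-1}E_jS^{a+1},
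\]
and the terms are shifted to make it even of degree zero. A \emph{monomial} is a product $\Sigma_{n_1}\cdots\Sigma_{n_l}$ with $l\ge0$.
\end{definition}

The differential squares to zero because $L^2\to E^2\to S^2$ is zero. In the even case, complexes of this kind were studied by Vera \cite{V1}, who categorified the higher Serre relations. We give a short argument that is insensitive to signs.

\begin{lemma}\label{lem:serre}
The following hold in the homotopy category of the Karoubi envelope of $\cH$.
\begin{enumerate}
\item[(a)] $EY\perp M$ and $M\perp YE$ for every word $Y$ and every monomial $M$.
\item[(b)] $\Sigma_n\cong0$ for $n>d$.
\item[(c)] For $n>0$, the complex $(S^cL^b)_{b+c=n}$, whose differential moves a strand from $L^b$ to $S^c$, is contractible.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) First let $M=\Sigma_n$. Identify $L^b$ and $S^a$ with the images of $\tau_{w_0}$, and number the $i$-strands of $EY$ from the left. By (R1), $\HOM(EY,L^bE_jS^a)$ is free over the dots at the source. It has a basis $v_J$, indexed by the subsets $J\subset\{1,\dots,n\}$ of size $b$. Here $v_J$ is a reduced diagram in which the strands in $J$ end to the left of the $j$-strand, the others end to its right, and any two that end on the same side cross. The differential $\partial$ takes the strand ending in position $b$ to the far right.

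If $1\in J$, that strand is strand $1$. It has crossed neither the $j$-strand nor any strand outside $J$. So $\partial v_J$ is a reduced diagram, equal to $\pm v_{J\setminus\{1\}}$ plus terms with fewer crossings. The elements $v_J$ and $\partial v_J$ with $1\in J$ therefore form a basis, and the complex is acyclic. Rotating all diagrams by $180^\circ$ gives the proof that $\Sigma_n\perp YE$.

For a general monomial, regard $\HOM(-,M)$ as a complex of modules over a quiver Hecke superalgebra. It is the induction product of the complexes $\HOM(-,\Sigma_{n_t})$, whose cohomology is supported on words beginning with $E_j$. By (R1), induction is exact, and an induced module is supported on shuffles of the supports of its factors. Such shuffles also begin with $E_j$. The argument for $\HOM(M,-)$ is symmetric.

(b) The only word of the relevant weight that does not begin with $E$ is $E_jE^n$. The square of the crossing on its first two strands factors through $EE_jE^{n-1}$. Modulo the dot $x_j$ on $E_j$, this square is a nonzero multiple of $x^d$, which generates the unit ideal of the nilHecke algebra when $n>d$. Degree zero multiples of $x_j$ are nilpotent, because the grading is bounded below. So $E_jE^n$ is a summand of a sum of shifts of $EE_jE^{n-1}$. By (a), $Y\perp\Sigma_n$ for every word $Y$, so $\Sigma_n$ is contractible.

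(c) This is the mirror image of the first argument in (a), with the $j$-strand deleted.
\end{proof}

\subsection{Conjugation by $\Theta$}

For $k=0$, the next proposition says that $E_j\Theta\approx\Theta\Sigma_d$. Relations of this form are known in simply-laced type \cite{CK,ALLR}, and in the geometric model of \cite{Lan}.

\begin{proposition}\label{prop:filtration}
Let $k\ge0$. In $\D$, the complex $E_jC_k$ is an iterated extension of shifts of the complexes $C_{k-d+n}\Sigma_n$, with one for each $n$ such that $\max(0,d-k)\le n\le d$. The term with the smallest $n$ is the subobject.
\end{proposition}

\begin{proof}
Shift the $E_j1_\lambda$, successively along each $\alpha_i$-string, so that $\tau\colon EE_j\to E_jE$ is even of degree zero. The maps $EE_jS^r\to E_jES^r\to E_jS^{r+1}$ make $E_jS$ a module. The isomorphism $\sigma$ induces isomorphisms $E_j(L^s)^\vee\to(L^s)^\vee E_j$. These commute with the differentials, because the definition of a mate gives
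\[
(\sigma E)\circ(E_j\eta)=(F\tau)\circ(\eta E_j).
\]
So $E_jC_k\cong K(E_jS)$, with $s-r=\lambda_i-k$.

Let $B_r$ be the total complex with terms $S^cL^bE_jS^a$ in degree $-b$, where $a+b+c=r$. It has two commuting differentials: that of Lemma~\ref{lem:serre}(c) and that of $\Sigma_{a+b}$. Left multiplication on $S^c$ makes $B=(B_r)$ a complex of modules. The action maps $S^cE_jS^a\to E_jS^{a+c}$ define a morphism $B\to E_jS$.

For each $r$, this morphism is split by the inclusion of the term with $b=c=0$. The quotient by that term is filtered by $a$, with contractible pieces by Lemma~\ref{lem:serre}(c). So $B_r\to E_jS^r$ is a homotopy equivalence. All our double complexes are bounded in each $\U_N$, so the total complex $K(B)$ is isomorphic to $E_jC_k$ in $\D$.

Now filter $B$ by the subcomplexes of modules on which $a+b\le n$. The $n$th piece of $K(B)$ has terms $(L^s)^\vee S^cL^bE_jS^a$ in degree $r-b=c+a$. It is therefore $C_{k'}\Sigma_n$ for some $k'$. The target of $\Sigma_n1_\lambda$ has $h_i$-weight $\lambda_i-d+2n$, and $s-c=\lambda_i-k+n$. Hence $k'=k-d+n$. The pieces with $n>d$ vanish by Lemma~\ref{lem:serre}(b), and those with $k'<0$ vanish by Proposition~\ref{prop:rankone}(a).
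\end{proof}

Write $T(X)=T_i(X)=\Theta X\Theta^{-1}$. For a set $\mathcal S$ of objects of $\D$, let $\la\mathcal S\ra_+$ be its closure under shifts, extensions, direct summands and $[-1]$. Let $\la\mathcal S\ra$ be the thick subcategory generated by $\la\mathcal S\ra_+$. Below, $M$ runs over monomials and $c$ over nonnegative integers.

\begin{corollary}\label{cor:generate}
\begin{enumerate}
\item[(a)] Each $M$ and each $T(M)$ lies in $\la\text{words}\ra_+$.
\item[(b)] Each word lies in $\la ME^c\ra_+$ and in $\la E^cT(M)\ra_+$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Propositions~\ref{prop:rankone}(a) and~\ref{prop:filtration}, $E_jE^{(k)}$ is an iterated extension of shifts of the $E^{(k-d+n)}T(\Sigma_n)$. For $k\le d$, the subobject is $T(\Sigma_{d-k})$. Induction on $k$ gives $T(\Sigma_n)\in\la\text{words}\ra_+$, and (a) follows. The same extension, with induction on the number of letters $E_j$, gives the second part of (b).

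The degree zero term $L^nE_j$ of $\Sigma_n$ is an extension of $\Sigma_n$ and the objects $L^bE_jS^a[1-a]$ with $a\ge1$. By induction on $n$, we get $E^nE_j\in\la\Sigma_{n'}E^c\ra_+$, where $n'\le n$. Induction on the number of letters $E_j$ now gives the first part of (b).
\end{proof}

\section{Faithfulness of bounded quotients}\label{sec:faithful}

To use Lemma~\ref{lem:serre}(a) in $\D$, we must know the morphisms between words there. In the even case, nondegeneracy of $\U$ is a theorem of Webster \cite{Web}. We give a direct argument in finite type, which also covers odd roots once the odd bubbles are set to zero.

Let $\bar\U_N$ and $\bar\D$ be defined as before, but modulo the odd bubbles. By (R2), the kernel of $\U_N\to\bar\U_N$ is nilpotent. Let $\mathsf B$ be the polynomial algebra on symbols for the even bubbles $b_{k,r}$.

\begin{proposition}\label{prop:faithful}
For words $Y,Y'$ and any weight $\lambda$, the map
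\[
\HOM_\cH(Y,Y')\otimes\mathsf B\longrightarrow\HOM_{\bar\U_N}(Y1_\lambda,Y'1_\lambda)
\]
is bijective in any given degree, for all large $N$. In particular, Lemma~\ref{lem:serre}(a) holds in $\bar\D$.
\end{proposition}

\begin{proof}
The map is onto by (R2), and its source is finite-dimensional in each degree. So it suffices to show that a homogeneous element $z=\sum_tr_t\otimes b_t$ that vanishes for all $N$ is zero. Let $\beta$ be the weight of $Y$, and let $p$ be large.

Choose $\kappa$ with all $\kappa_k=2p$. Let $a_k\in\kk[u]$ be the generic monic polynomial of degree $2p$, using only even powers of $u$ if $k$ is odd. Thus $\kk$ is the polynomial ring on the coefficients. Since $\g$ has finite type, $-\lambda-\kappa$ has a dominant conjugate $\kappa'$. Put $\gamma=\kappa'+\lambda+\kappa$. Then $\gamma-\kappa'$ is an extremal weight of $\cL(\kappa')$.

Let $\cL=\cL(a')$, where $a'_k=u^{\kappa'_k}a_k$. Words of weight $\gamma$ give objects of $\cL_\lambda$. The odd bubbles vanish on $\varnothing$, hence on $\cL$. So $\bar\U_N$ acts on $\cL$ for large $N$, and $z$ acts by zero.

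Choose a nonzero finite-dimensional graded module $V$ over the cyclotomic algebra of $\cL(\kappa')$ for words of weight $\gamma$. Choose a nonzero $v\in V$ of top degree, supported on a single word $Z$. All dots kill $v$. Let $R$ be the cyclotomic algebra of $\cL(a)$ for words of weight $\beta$, viewed as a left module over itself. Form the induced module $R\circ(V\otimes\kk)$, with $V$ on the right.

We claim that $a'_k(x)$ on the rightmost strand kills this module. In its shuffle basis, the rightmost strand comes either from $V$ or from $R$. The vectors of the first kind span a subspace that is stable under this dot and killed by $x^{\kappa'_k}$. Modulo that subspace, the dot acts up to sign as the rightmost dot of $R$. For odd $k$, the polynomial $a_k$ is even, so the sign does not matter, and $a_k(x)$ kills the quotient. This proves the claim.

Hence the relation $z=0$ on $YZ\varnothing\in\cL$ may be applied to $1\otimes v$. Slide the bubbles through $Z$. The terms with dots kill $v$, so we obtain
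\[
\sum_t\chi(b_t)\,r_t=0\quad\text{in }R.
\]
Here, by (R3), $\chi\colon\mathsf B\to\kk$ is a homomorphism sending the $b_{k,r}$ with $r\le2p$ to nonzero multiples of the generators of $\kk$. So $\chi$ is injective in degrees at most $4p$. The grading on $\cH$ in weight $\beta$ is bounded below, so the cyclotomic ideal defining $R$ begins in a degree that tends to infinity with $p$. For large $p$ we conclude that $z=0$.
\end{proof}

\section{Braid relations}\label{sec:braid}

\subsection{Semistable complexes}

Let $I=\{i,j\}$ and $m=m_{ij}$. We work in $\bar\D$ and put $\cN=\la\text{words}\ra$. Let $\omega$ be the skew form on the root lattice with $\omega(\alpha_i,\alpha_j)=1$. Both simple reflections change its sign. The following condition is modelled on cuspidal modules for quiver Hecke algebras \cite{McN1,TW}.

\begin{definition}
An object $X\in\cN$ of weight $\beta$ is \emph{$i$-semistable} if $X\perp YZ$ for all words $Y,Z$ with $\omega(\wt Z,\beta)>0$. It is \emph{$j$-semistable} if the same holds whenever $\omega(\wt Z,\beta)<0$. We let $h(X)$ be the least $r$ such that $\HOM(X,Y[r])\neq0$ for some word $Y$.
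\end{definition}

\begin{lemma}\label{lem:reflect}
Let $X\ne0$ be $i$-semistable, of weight $\beta\notin\mathbb Z\alpha_i$. Then $T_i(X)$ lies in $\cN$ and is $j$-semistable, and $h(T_iX)=h(X)$. The same holds with $i$ and $j$ exchanged.
\end{lemma}

\begin{proof}
We use the notation of Section~\ref{sec:serre}. Since $\omega(\alpha_i,\beta)>0$, we have $X\perp YE$ for every word $Y$. By Corollary~\ref{cor:generate}(b), $\cN$ is generated by $\la M\ra$ and $\la YE\ra$. By Proposition~\ref{prop:faithful}, $\la M\ra\perp\la YE\ra$. So $X$ is a summand of the middle term of a triangle $X'\to\tilde X\to X''$ with $X'\in\la M\ra$ and $X''\in\la YE\ra$. The inclusion of $X$ factors through $X'$, so $X\in\la M\ra$. Corollary~\ref{cor:generate}(a) now gives $TX\in\cN$.

Next we claim that
\begin{equation}\label{eq:perp}
TX\perp E^cT(M)\qquad\text{for }c>0.
\end{equation}
By Proposition~\ref{prop:rankone}(b), $T^{-1}(E)\approx F[1]$. So \eqref{eq:perp} is equivalent to $X\perp F^cM$, that is, to $E^cX\perp M$. This holds by Proposition~\ref{prop:faithful}.

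Let $Y,Z$ be words with $\omega(\wt Z,s_i\beta)<0$. By Corollary~\ref{cor:generate}(b), $Z$ is built from objects $E^bT(M_2)$, and $YE^b$ from objects $E^cT(M_1)$. So it suffices to prove $TX\perp E^cT(M_1M_2)$. For $c>0$ this is \eqref{eq:perp}. For $c=0$ it says that $X\perp M_1M_2$. Now $\wt M_2=s_i(\wt Z)+b\alpha_i$, so
\[
\omega(\wt M_2,\beta)=-\omega(\wt Z,s_i\beta)+b\,\omega(\alpha_i,\beta)>0.
\]
Hence $X\perp M_1M_2$ by the semistability of $X$. Thus $TX$ is $j$-semistable.

Finally, Corollary~\ref{cor:generate}(a) shows that
\[
\HOM(X,M[r])=\HOM(TX,T(M)[r])
\]
vanishes both for $r<h(X)$ and for $r<h(TX)$. Every word lies in $\la E^cT(M)\ra_+$, so \eqref{eq:perp} gives $h(TX)\ge h(X)$. Every word lies in $\la ME^c\ra_+$, and $X\perp ME^c$ for $c>0$, so $h(X)\ge h(TX)$.
\end{proof}

For a sequence $\bi=(i_1,\dots,i_l)$ write $\Theta_\bi=\Theta_{i_1}\cdots\Theta_{i_l}$. Define $k^*$ by $w_0\alpha_k=-\alpha_{k^*}$.

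\begin{proposition}\label{prop:key}
Let $\bi=(\dots,j,i)$ be the alternating sequence of length $m-1$ ending in $i$. Then $\Theta_\bi E_j\approx E_{j^*}\Theta_\bi$ and $\Theta_\bi F_j\approx F_{j^*}\Theta_\bi$ in $\D$.
\end{proposition}

\begin{proof}
The object $E_j$ is $i$-semistable, vacuously, and $h(E_j)=0$. The roots $\alpha_j,\ s_i\alpha_j,\ s_js_i\alpha_j,\dots$ remain positive for $m-1$ steps and end at $\alpha_{j^*}$. So Lemma~\ref{lem:reflect} applies $m-1$ times. It shows that $X=\Theta_\bi E_j\Theta_\bi^{-1}$ is an object of $\cN$ of weight $\alpha_{j^*}$, with $h(X)=0$.

The only word of this weight is $E_{j^*}$, and its endomorphism algebra is connected graded. So $X$ is represented by a bounded complex of sums of shifts of $E_{j^*}$ that is minimal, meaning that its differentials have entries in the radical. Suppose that its first and last terms lie in degrees $a<b$. An isomorphism from a summand of $X^a$ to a shifted summand of $X^b$ is then a chain map, and by minimality it is not null-homotopic. This is impossible, since
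\[
\HOM(X,X[b-a])\cong\HOM(E_j,E_j[b-a])=0.
\]
So $X$ lies in a single degree, which is $0$ because $h(X)=0$. It is indecomposable because $E_j$ is. Thus $X\approx E_{j^*}$ in $\bar\D$.

Reduction modulo a nilpotent ideal preserves minimal complexes and gives a bijection on indecomposables. Therefore $X_N\approx E_{j^*}$ in each $K^b(\U_N)$, and Lemma~\ref{lem:recognize} gives the first relation. The second follows by taking adjoints.
\end{proof}

\subsection{The longest element}

In the next lemma $\g$ has any finite type.

\begin{lemma}\label{lem:w0}
Let $\bi$ be a reduced expression for $w_0$ such that
\begin{equation}\label{eq:w0}
\Theta_\bi E_k\approx F_{k^*}\Theta_\bi[1]\qquad\text{for all }k\in I.
\end{equation}
Then $\Theta_\bi1_\lambda$ has position $\hgt(w_0\nu-\lambda)$ at $\nu$.
\end{lemma}

\begin{proof}
We may assume $1_\nu\ne0$ in $\U_N^\nu$. The weights of the 2-representation $\U_N^\nu1_\nu$ are all at least $\nu$. They form a $W$-stable set, as the $\Theta_k$ are invertible. So $\nu$ is antidominant.

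If $w^{-1}\alpha_k$ is positive, then $n=-(w\nu)_k\ge0$, and $s_kw\nu+\alpha_k=s_kw(\nu-w^{-1}\alpha_k)$ is not a weight. Hence $\Theta_k$ acts in weight $w\nu$ as a shift of $E_k^{(n)}[-n]$. It follows that $\Theta_\bi1_\nu$ is concentrated in degree $\hgt(w_0\nu-\nu)$. If $Y$ is a word of weight $\lambda-\nu$, then \eqref{eq:w0} shows that $\Theta_\bi Y1_\nu$ is concentrated in degree $\hgt(w_0\nu-\nu)-\hgt(\lambda-\nu)$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $\U$ be the Kac--Moody 2-supercategory over $\Bbbk$ of an arbitrary generalized Cartan matrix, and let $\V$ be an integrable 2-representation. Let $i\neq j$ with $m=m_{ij}<\infty$. Let $\bi=(i,j,\dots)$ and $\bj=(j,i,\dots)$ be the alternating sequences of length $m$. For every weight $\lambda$ there is an even isomorphism
\[
\Theta_\bi1_\lambda\cong\Pi^{|i||j|\lambda_i\lambda_j}\,\Theta_\bj1_\lambda
\]
of functors on $K^b(\V_\lambda)$. If $\U$ and $\V$ are graded, it has degree zero.
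\end{theorem}

\begin{proof}
By Lemma~\ref{lem:acts}, we may assume $I=\{i,j\}$ and prove the statement in $\D$.

\emph{The relation up to shift.} Both reduced expressions $(i_1,\dots,i_m)$ of $w_0$ satisfy \eqref{eq:w0}. For $k=i_m$, apply Proposition~\ref{prop:rankone}(b) to $\Theta_{i_m}$, and then Proposition~\ref{prop:key} to the first $m-1$ factors. For $k\neq i_m$, we have $k^*=i_1$. Apply Proposition~\ref{prop:key} to the last $m-1$ factors, and then Proposition~\ref{prop:rankone}(b) to $\Theta_{i_1}$.

By Lemmas~\ref{lem:w0} and~\ref{lem:position}, the complex $\Theta_\bj^{-1}\Theta_\bi1_\lambda$ is isomorphic to a 1-morphism in each $\U_N$. Its class is $[1_\lambda]$, since the operators $\theta_i,\theta_j$ satisfy the braid relation on an integrable module \cite{Ti}. Lemma~\ref{lem:recognize} gives $\Theta_\bi1_\lambda\approx\Theta_\bj1_\lambda$.

\emph{The shift.} Let $\nu$ be the antidominant conjugate of $\lambda$, with $\nu_i=-a$ and $\nu_j=-b$. We evaluate both sides on $\cL(-\nu)$. Each weight $\mu\in W\nu$ has a unique indecomposable object up to shift. On it, $\Theta_k$ acts as $q_k^nE_k^{(n)}[-n]$ if $\mu_k=-n\le0$, where $q_k$ is the shift $q$ attached to $k$. It acts as $F_k^{(n)}$ if $\mu_k=n\geq0$. On these objects, $F_k^{(n)}$ is inverse to $E_k^{(n)}$ up to a shift depending only on $n$, $d_k$ and $|k|$.

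The steps of either reduced expression correspond to the positive roots, and the triple $(\mu_k,d_k,|k|)$ at a step depends only on the root. So all these shifts contribute equally to the two sides. What remains is the total shift produced by the maps $E_k^{(n)}$ and their inverses around the orbit $W\nu$. If $ab=0$, the orbit is a path and this shift is trivial.

Otherwise the orbit is a $2m$-gon. We must compare the two products of divided powers that lead from $\nu$ to $w_0\nu$, applied to $\varnothing$. They have the same degree, by the quantum Verma identity \cite[39.3.7]{Lus}. If $i$ and $j$ are even, there is no parity to consider. If $m=2$, the products are related by $ab$ crossings, of total parity $|i||j|ab\equiv|i||j|\lambda_i\lambda_j$.

In the only remaining case, up to exchanging $i$ and $j$, the root $i$ is odd, $j$ is even, $d_{ij}=2$ and $d_{ji}=1$. The two products are
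\[
E_j^{(b)}E_i^{(a+2b)}E_j^{(a+b)}E_i^{(a)}\qquad\text{and}\qquad E_i^{(a)}E_j^{(a+b)}E_i^{(a+2b)}E_j^{(b)}.
\]
Normalize $d_i=1$ and $d_j=2$. Inspecting the generators shows that the parity of a diagram in $\cH$ is half its degree plus its number of two-coloured crossings. The two products have the same block sizes, so the isomorphism between them is a combination of diagrams of degree zero. In each underlying word there are $(a+b)(a+2b)$ pairs with an $i$ to the right of a $j$. So these diagrams have an even number of two-coloured crossings, and the isomorphism is even.
\end{proof}

In particular, up to a parity shift, $\Theta_\bi1_\lambda$ depends only on the element $w\in W$ of which $\bi$ is a reduced expression. We denote it by $\Theta_w1_\lambda$.

\section{Applications}\label{sec:app}

\subsection{Action of the Artin group}

Let $\g$ be symmetrizable, with homogeneous parameters, so that $\U$ is graded. The description of $\END(1_\lambda)$ in (R2) and the 2-representations $\cL(\kappa)$ of (R3) are available in this generality. Let $\mathcal T$ be the set of weights conjugate to a dominant or an antidominant weight. Let $\mathrm{Br}$ be the Artin group of $W$, with generators $\varsigma_i$.

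\begin{theorem}\label{thm:coherent}
For $i\in I$ and $\lambda\in\mathcal T$ there are complexes $\tilde\Theta_i1_\lambda$, obtained from $\Theta_i1_\lambda$ by a shift and a homological shift, with the following property. For every integrable 2-representation $\V$ with weights in $\mathcal T$, there is a monoidal functor from $\mathrm{Br}$ to the autoequivalences of $K^b(\V)$ sending $\varsigma_i$ to $\tilde\Theta_i$.
\end{theorem}

\begin{proof}
Fix an orbit $O\subset\mathcal T$. Let $\cL$ be the 2-representation $\cL(\kappa)$ with $-\kappa\in O$, or, if there is none, the twist by the Chevalley involution \cite[\S3]{BE} of the one with $\kappa\in O$. For $\lambda\in O$, the category $K^b(\cL_\lambda)$ is equivalent to that of the generating weight. So it has a unique indecomposable $P_\lambda$, up to shift and homological shift, and $\END(P_\lambda)=\Bbbk$.

Choose the $P_\lambda$. Define $\tilde\Theta_i1_\lambda$ by requiring that $\tilde\Theta_iP_\lambda\cong P_{s_i\lambda}$, and fix such isomorphisms. Fix also adjoint inverses of the $\tilde\Theta_i$. For each expression $\mathbf b$ in the $\varsigma_i^{\pm1}$, with image $w\in W$, we obtain an isomorphism $\psi_{\mathbf b}\colon\tilde\Theta_{\mathbf b}P_\lambda\to P_{w\lambda}$. These are compatible with cancelling inverse letters.

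By Theorem~\ref{thm:main}, the two sides of a braid relation for the $\tilde\Theta_i$ agree up to shift and homological shift. Evaluating on $P_\lambda$ shows that both shifts are trivial. Rescale each braid isomorphism, in the rank two category $\D$, to be compatible with $\psi$. A sequence of braid moves, cancellations and insertions from $\mathbf b$ to $\mathbf b'$ now gives an isomorphism $\tilde\Theta_{\mathbf b}\cong\tilde\Theta_{\mathbf b'}$. It suffices to show that a sequence from $\mathbf b$ to itself gives the identity. These isomorphisms are then canonical and compatible with concatenation, so they define the monoidal functor.

Let $P$ be the sum of the terms of a bounded complex over $\V_\lambda$. Let $\V'$ be the quotient of $\dot\U1_\lambda$ by the 1-morphisms that kill both $P$ and $P_\lambda$. This is an integrable 2-representation. Our sequence acts on $\tilde\Theta_{\mathbf b}1_\lambda\in K^b(\V')$ by an even automorphism of degree zero. Since $\tilde\Theta_{\mathbf b}$ is an equivalence and $\END(1_\lambda)$ is connected, this automorphism is a scalar. Evaluating on $P_\lambda$ shows that the scalar is $1$. Evaluating on the given complex proves the theorem.
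\end{proof}

\subsection{Finite type}

\begin{corollary}\label{cor:w0}
Let $\g$ have finite type. Then $\Theta_{w_0}E_k\approx F_{k^*}\Theta_{w_0}[1]$ for all $k$. If an integrable 2-representation $\V$ is generated by objects of weight $\nu$ that are killed by all $F_k$, then $\Theta_{w_0}[\hgt(w_0\nu-\lambda)]$ restricts to an equivalence $\V_\lambda\to\V_{w_0\lambda}$.
\end{corollary}

\begin{proof}
We first show that $w\alpha_k=\alpha_l$ implies $\Theta_wE_k\approx E_l\Theta_w$, by induction on the length of $w$. If $w\ne1$, choose $i$ with $w\alpha_i<0$. Write $w=w'u$, with $u\in\la s_i,s_k\ra$ and $w'$ minimal in its coset. Since $w'\alpha_i$ and $w'\alpha_k$ are positive and $w\alpha_k$ is simple, $u\alpha_k$ is simple. As $u\ne1$, it is the alternating product of length $m_{ik}-1$ ending in $s_i$. Apply Proposition~\ref{prop:key} to $u$ and the inductive hypothesis to $w'$.

Taking $w=w_0s_k$, passing to adjoints and using Proposition~\ref{prop:rankone}(b) gives \eqref{eq:w0}. The last statement follows from Lemma~\ref{lem:w0}, together with Lemma~\ref{lem:position}(b) for the inverse.
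\end{proof}

The next result concerns the problem, studied in \cite{ALLR,McN}, of lifting Lusztig's symmetries to the 2-category itself.

\begin{corollary}
Let $\g$ have finite type, with all simple roots even. Conjugation by the $\Theta_i$ defines autoequivalences of the homotopy 2-category $K^b(\dot\U)$ that satisfy the braid relations.
\end{corollary}

\begin{proof}
Adjunction and the $\mathfrak{sl}_2$ relations express every morphism space of $\dot\U$ as a summand of a sum of morphism spaces between words. There are no odd bubbles, so Proposition~\ref{prop:faithful} shows that $K^b(\dot\U)\to\D$ is fully faithful on 2-morphisms. Its image is thick and is closed under composition and adjoints. The image contains $T_i^{\pm1}(E_i)$ by Proposition~\ref{prop:rankone}. For $j\neq i$ it contains $T_i^{-1}(E_j)\approx\Sigma_{d_{ij}}$ and $T_i(E_j)$, by Proposition~\ref{prop:filtration} and Corollary~\ref{cor:generate}. So it is stable under $T_i^{\pm1}$. The braid relations follow from those in $\D$.
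\end{proof}

\subsection{Spin blocks of symmetric groups}

Let $\Bbbk$ be algebraically closed of characteristic $p=2\ell+1$, and let $\g$ have type $A_{2\ell}^{(2)}$, with vertices $0,\dots,\ell$ and null root $\delta$. Up to a Clifford factor, the spin blocks of weight $d$ are Morita superequivalent to the cyclotomic quiver Hecke superalgebras $R^{\Lambda_0}_{\mathrm{cont}(\rho)+d\delta}$, where $\rho$ runs over the $\bar p$-cores; see \cite{KKT} and \cite[\S6.3]{ELV}. The corresponding weights form the orbit $W(\Lambda_0-d\delta)$.

\begin{corollary}
The Artin group of $W$ acts on
\[
\bigoplus_\rho D^b\big(R^{\Lambda_0}_{\mathrm{cont}(\rho)+d\delta}\text{-}\mathrm{smod}\big)
\]
by shifts of the Chuang--Rouquier equivalences. In particular, the Artin group on the generators $\varsigma_1,\dots,\varsigma_\ell$ acts on $D^b(R^{\Lambda_0}_{d\delta}\text{-}\mathrm{smod})$.
\end{corollary}

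\begin{proof}
Finite-dimensional supermodules over the algebras $R^{\Lambda_0}_\beta$ form an integrable 2-representation with weights in $\mathcal T$, on which the $E_i$ and $F_i$ are exact \cite[\S6.2]{ELV}. So the action of Theorem~\ref{thm:coherent} descends to derived categories. It preserves each $W$-orbit of weights, and $s_1,\dots,s_\ell$ fix $\Lambda_0-d\delta$.
\end{proof}

\end{document}
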